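\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Limit theory under $k$-monotone constraints]{Localization and limit theory for least squares and likelihood ratio statistics under $k$-monotone constraints}
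\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop the local and global asymptotic theory of estimation and testing under the constraint that the $k$th derivative is nonnegative, for every $k\geq 2$. The basis is a pair of deterministic theorems on the optimality conditions: the estimator localizes at the scale $n^{-1/(2k+1)}$, and its dependence on distant data decays rapidly. The first theorem solves the gap problem of Balabdaoui and Wellner. Together they give pointwise limit laws in $k$-monotone regression and for the maximum likelihood and least squares estimators of a $k$-monotone density; for $k\geq 3$ the latter had been derived only under a conjecture. We also obtain central limit theorems with explicit centering for the $\ell_p$ loss and the log-likelihood ratio statistic, and the exact asymptotic power of the likelihood ratio test. The squared loss, the number of knots and the log-likelihood ratio statistic are asymptotically in the ratio $(2k-1):2k:(2k+1)$. In particular, both conjectures of Han, Sen and Shen on $k$-monotone cones hold.
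\end{abstract}

\maketitle

\section{Introduction}

\subsection{Estimation and testing under $k$-monotonicity}

Let $Y=\mu+\xi$ with $\xi\sim\mathcal N(0,I_n)$, and suppose that $\mu$ belongs to the cone
\[
K_k\equiv\{\mu\in\R^n:\nabla^k\mu\geq 0\},\qquad (\nabla\mu)_i\equiv\mu_{i+1}-\mu_i .
\]
The cases $k=1,2$ are isotonic and convex regression. The least squares estimator (LSE) $\hat\mu$ is the projection of $Y$ onto $K_k$, and an index $i$ is a \emph{knot} if $(\nabla^k\hat\mu)_i>0$. The likelihood ratio test (LRT) of $\mu=\mu_0$ against $\mu\in K_k$ uses the log-likelihood ratio statistic (LRS)
\[
T(Y)\equiv\|Y-\mu_0\|^2-\|Y-\hat\mu\|^2 .
\]

Han, Sen and Shen \cite{HSS} gave a general theory for the null distribution and power of this test under convex constraints. Applying it requires precise local information about $\hat\mu$. They obtained such information for $k=1$ from the min-max formula, and conjectured that their conclusions extend to every $k$ \cite[Section 4.3]{HSS}. They also conjectured that the statistical dimension of $K_k$ has order $\log n$ \cite[Section 4.5]{HSS}. (Our $K_k$ is their $K_{\uparrow,k-1}$.)

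The obstacle behind the first conjecture is much older. Near a point where the $k$th derivative of the truth is positive, consecutive knots should be $\mathcal O_{\mathbf P}(n^{-1/(2k+1)})$ apart on the unit interval. This is the \emph{gap problem}. It was solved for $k=2$ in \cite{Mam,GJWb}. For $k\geq 3$, Balabdaoui and Wellner \cite{BW07}, working with densities, derived the gap bound and a pointwise limit theory from a conjecture on Hermite spline interpolation, which was later shown to be false \cite{BFW}. Global limit theorems need more than the gap bound: one must also control the dependence between distant parts of the estimator. We know of no published result of this kind even for $k=2$.

\subsection{Main results}

We resolve both difficulties for all $k\geq 2$. Let $\mu_i=f(i/n)$, where $f^{(k)}$ is positive and Lipschitz, and put
\begin{equation}\label{eq:Lambda}
N\equiv n^{1/(2k+1)},\qquad \Lambda_f\equiv N\int_0^1 f^{(k)}(x)^{2/(2k+1)}\,dx .
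\end{equation}

\subsubsection{Local theory}
The probability that a given interior window of $rn/N$ indices has no knot is at most $C\exp(-r^{2k+1}/C)$. There is a stationary process $\UU$, depending on $k$ only, such that for $x_0\in(0,1)$ and $i=\lceil nx_0\rceil$,
\[
n^{k/(2k+1)}(\hat\mu_i-\mu_i)\to_d f^{(k)}(x_0)^{1/(2k+1)}\,\UU(0),
\]
jointly with the first $k-1$ derivatives (Theorem \ref{thm:point}). The same process is the limit for the maximum likelihood estimator (MLE) and the LSE of a $k$-monotone density (Theorem \ref{thm:density}). Thus the gap bound and the pointwise limit theory predicted in \cite{BW07} hold unconditionally.

\subsubsection{Normal approximation and power}
There are constants $\cc,\vv>0$, depending on $k$ only, such that under the null $\mu_0=(f_0(i/n))_i$,
\[
\frac{T(Y)-(2k+1)\cc\Lambda_{f_0}}{\sqrt{\vv\Lambda_{f_0}}}\to\mathcal N(0,1)\quad\text{in total variation}.
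\]
Uniformly over smooth alternatives, the asymptotic power is that of a normal shift by $\|\mu-\mu_0\|^2/\sqrt{\vv\Lambda_{f_0}}$ (Theorem \ref{thm:lrt}).

\subsubsection{Loss and number of knots}
The $\ell_p$ loss is asymptotically normal for $1\leq p<2+1/(2k)$, and
\begin{equation}\label{eq:ratio}
\frac{\|\hat\mu-\mu\|^2}{\text{number of knots}}\to 1-\frac1{2k}\quad\text{in probability}
\end{equation}
(Theorem \ref{thm:loss}). So the loss can be read off the fit, with no tuning and no nuisance parameter.

\subsection{The method}

We avoid interpolation at the knots, whose error depends badly on their configuration. We work instead with the estimation error $u$ and the Lagrange multiplier $H\geq 0$ together. Multiplying the complementarity condition by a cutoff gives an identity for the local energy $\int(u^2+H)$. This energy is quadratic in $u$ but \emph{linear} in $H$. When it is small, the terms created by the cutoff are therefore of lower order, and smallness passes from each scale to the next until the noise takes over. This proves localization.

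Localization in turn shows that two solutions with the same data both have knots in every sufficiently long window. The difference of their multipliers then vanishes in every such window. This yields a Poincar\'e inequality, and with it exponential decay of the difference.

\subsection{Related literature}

For $k=1$, the central limit theorem for the $\ell_p$ loss is due to \cite{GHL,KL,Dur}, and the expected number of knots was found in \cite{MW}. The counterpart of the identity behind \eqref{eq:ratio} appears in \cite{Gro}. For $k=2$, the pointwise rate is due to \cite{Mam}, the limit law and the limiting `invelope' process to \cite{GJWa,GJWb}, and uniform rates to \cite{DFJ}. For general $k$, characterizations, consistency and pointwise minimax lower bounds for densities are in \cite{BW10}, and Hellinger rates in \cite{GW}. The note \cite{BFW} suggests a way around the false conjecture, but we are not aware of an unconditional proof of the limit theory for any $k\geq 3$. Sup-norm rates for nonparametric LSEs are the subject of the recent preprint \cite{Sup}; we claim no novelty for the sup-norm bound implied by Theorem \ref{thm:point}.

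The techniques are adapted from partial differential equations. Energy estimates as a replacement for the maximum principle in higher order problems are used in \cite{Ber}. The decay estimate is a form of Saint-Venant's principle \cite{Tou}. Iterating down to a random minimal scale is standard in quantitative homogenization \cite{AS}.

\subsection{Organization}

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:theory} states the deterministic theorems and introduces the limit process. Section \ref{sec:ex} contains the statistical results. The proofs are in Sections \ref{sec:pf3} and \ref{sec:pf4}.

\subsection{Notation}

Throughout, $k\geq 2$ and $A\geq 2$ are fixed. Constants $C,c>0$ may change from line to line and depend only on $k$, $A$ and the exponents in the statement at hand. We write $I_R(x)\equiv[x-R,x+R]$ and $I_R\equiv I_R(0)$, and $\osc_I$ for the oscillation on $I$. Suprema of derivatives are essential suprema. The Euclidean norm is $\|\cdot\|$. Brownian motions are standard and two-sided.

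\section{Preliminaries: optimality conditions and splines}\label{sec:prelim}

The LSE is characterized by a multiplier $h\in\R^{n-k}$:
\begin{equation}\label{eq:kkt}
\hat\mu-Y=(\nabla^k)^\top h,\qquad h\geq 0,\qquad h_i(\nabla^k\hat\mu)_i=0\ \text{ for all } i.
\end{equation}
Let $\mu\in K_k$ be the true mean, $v\equiv\hat\mu-\mu$, and $T_\mu\equiv\|Y-\mu\|^2-\|Y-\hat\mu\|^2$. Then \eqref{eq:kkt} gives
\begin{equation}\label{eq:Tid}
\ip{\xi}{v}=\|v\|^2+\ip{h}{\nabla^k\mu},\qquad T_\mu=\|v\|^2+2\ip{h}{\nabla^k\mu}.
\end{equation}
Let $\hat d$ be $k$ plus the number of knots, and $\delta_{K_k}\equiv\E\|\Pi_{K_k}(\xi)\|^2$ the statistical dimension. We quote three facts.

\begin{lemma}\label{lem:quoted}
\begin{enumerate}
\item \cite[Section 6.5]{HSS} $\delta_{K_k}\leq C\log(en)$.
\item \cite[Proposition 5.1]{HSS}
\[
d_{\mathrm{TV}}\bigg(\frac{T_\mu-\E T_\mu}{\sqrt{\var T_\mu}},\mathcal N(0,1)\bigg)\leq \frac{C(\E\|v\|^2)^{1/2}}{\var T_\mu}.
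\]
\item $\E\hat d=\E\ip{\xi}{v}$ and $\E(\ip{\xi}{v}-\hat d)^2=\E\|v\|^2+\E\hat d$.
\end{enumerate}
\end{lemma}

Part (3) consists of the first and second order Stein identities \cite{BZ}, since the Jacobian of $\hat\mu$ is a.e.\ an orthogonal projection of rank $\hat d$ \cite{MW}.

\begin{lemma}\label{lem:poly}
Let $I$ be an interval of length $\theta$, and suppose $\osc_I g^{(k-1)}\leq M$. For $0\leq j<k$:
\begin{enumerate}
\item $\sup_I|g^{(j)}|\leq C\theta^{k-1-j}M+C\theta^{-1-j}\int_I|g|$.
\item If each of the $2k$ equal closed subintervals of $I$ contains a point where $|g|\leq\kappa$, then $\sup_I|g^{(j)}|\leq C\theta^{k-1-j}M+C\theta^{-j}\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Scale to $\theta=1$. Then $g$ is a polynomial of degree less than $k$ plus a function whose derivatives of order less than $k$ are bounded by $M$. The coefficients of the polynomial are controlled by its $L^1$ norm, and also by its values at $k$ points at mutual distance at least $1/(2k)$.
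\end{proof}

Let $B_m$ be the $m$-fold convolution of $\mathbf 1_{[-1/2,1/2)}$. The integer translates of $B_m$ are nonnegative, sum to one, and those not vanishing on a given knot interval are linearly independent there \cite{dB}. For $s(y)=\sum_i c_iB_m(y-i)$ and $j<m$ we therefore have
\begin{equation}\label{eq:spl}
s^{(j)}(y)=\sum_i(\nabla^jc)_iB_{m-j}(y-i-j/2),\qquad |c_i|\leq C_m\sup_{I_1(i)}|s| .
\end{equation}
Applying the bound to $s-s(y)$ gives, for $m\geq 2$,
\begin{equation}\label{eq:spl2}
|s(y)-c_i|\leq C_m\sup_{I_1(i)}|s'|,\qquad y\in I_1(i).
\end{equation}

\section{Theory}\label{sec:theory}

\subsection{Localization}

The optimality conditions of all our estimators have the following form.

\begin{definition}\label{def:sol}
Let $J$ be an interval and $\eta\geq 0$. Let $a,\omega:J\to[1/A,A]$ be measurable and let $W:J\to\R$ be measurable and locally bounded. A pair $(u,H)$ of continuous functions with $H\geq 0$ is an \emph{$\eta$-solution with data $(a,\omega,W)$} if, with derivatives taken as distributions,
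\begin{enumerate}
\item[(i)] $\nu\equiv u^{(k)}+a$ is a nonnegative measure;
\item[(ii)] $(-1)^kH^{(k)}=\omega u-W'$;
\item[(iii)] $H(t)\leq\eta\sup_{I_\eta(t)\cap J}|H'|$ at every point $t$ of the support of $\nu$.
\end{enumerate}
The points of the support of $\nu$ are the \emph{knots}. For $\eta=0$, (iii) means that $H$ vanishes at the knots, and the solution is called \emph{exact}.
\end{definition}

Here $u$ is the estimation error, $a$ the $k$th derivative of the truth and $W'$ the noise. The weight $\omega$ accommodates the MLE, and $\eta$ accommodates discretization. Since $k\geq 2$, both $u$ and $H$ are locally Lipschitz. Define
\[
E(x,R)\equiv R^{-2k-1}\int_{I_R(x)}(u^2+H),\qquad \rho(x,R)\equiv R^{-k-1}\osc_{I_R(x)}W .
\]
The rescaling
\begin{equation}\label{eq:scale}
(u,H,W)\mapsto\big(R^{-k}u,\ R^{-2k}H,\ R^{-k-1}W\big)(x+R\,\cdot)
\end{equation}
maps $\eta$-solutions to $(\eta/R)$-solutions, and turns $E(x,R),\rho(x,R)$ into $E(0,1),\rho(0,1)$.

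\begin{theorem}\label{thm:loc}
There are $\epsilon_0,c_0\in(0,1/4)$, depending on $k$ and $A$ only, such that the following hold for every $\eta$-solution.
\begin{enumerate}
\item Let $\epsilon\leq\epsilon_0$, $0<r\leq R_0$ and $I_{R_0}(x)\subset J$. Suppose
\[
E(x,R_0)\leq\epsilon,\qquad \eta\leq c_0\epsilon r,\qquad \sup_{r\leq R\leq R_0}\rho(x,R)\leq c_0\epsilon .
\]
Then $E(x,R)\leq 2^{2k+1}\epsilon$ for all $R\in[r,R_0]$.
\item Call $x$ \emph{regular at scale $R$} if $I_R(x)\subset J$, $E(x,R)\leq 2^{2k+1}\epsilon_0$, $\rho(x,R)\leq 1$ and $\eta\leq R/4$. In that case $I_R(x)$ contains a knot, $\nu(I_{R/2}(x))\leq CR$, and for $0\leq j<k$,
\[
\sup_{I_{R/2}(x)}|u^{(j)}|\leq CR^{k-j},\qquad \sup_{I_R(x)}|H^{(j)}|\leq CR^{2k-j}.
\]
\end{enumerate}
\end{theorem}

In particular, under the hypotheses of (1), $x$ is regular at scale $r$. The hypothesis on $E(x,R_0)$ amounts to consistency at a macroscopic scale, with no rate. For Brownian noise $\rho(x,R)$ has order $R^{-k-1/2}$, so the iteration continues down to a scale of order one.

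\subsection{Decay of dependence}

\begin{theorem}\label{thm:stab}
Let $(u_i,H_i)$, $i=1,2$, be $\eta$-solutions with data $(a_i,1,W_i)$, and let $r,M\geq 1$. Suppose that every point of $I\equiv I_{2Mr}(x)$ is regular at scale $r$ for both. Then
\begin{align*}
&\int_{I_r(x)}\big\{(u_1-u_2)^2+(H_1-H_2)^2\big\}\\
&\qquad\leq Cr^{4k+1}\Big(e^{-cM}+\sup_I|a_1-a_2|^2+\osc_I(W_1-W_2)+\eta\Big).
\end{align*}
\end{theorem}

\subsection{The limit process}

\begin{theorem}\label{thm:limit}
Let $W$ be a Brownian motion.
\begin{enumerate}
\item Almost surely there is exactly one exact solution $(\UU,\HH)$ on $\R$ with data $(1,1,W)$ such that $E(0,R)\to 0$ as $R\to\infty$. It is a measurable function of the increments of $W$, it is stationary, and $\UU(0),\HH(0)$ have moments of all orders.
\item If $(\UU^*,\HH^*)$ is built from a Brownian motion with the same increments as $W$ on $I_R$, then $\E\int_{I_1}(|\UU-\UU^*|+|\HH-\HH^*|)\leq Ce^{-c\sqrt R}$.
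\item For all $p\geq 1$ and $q\geq 0$, the limit
\[
\vv(p,q)\equiv\lim_{b\to\infty}\frac1b\var\int_0^b\big(|\UU|^p+q\HH\big)
\]
exists and lies in $(0,\infty)$.
\end{enumerate}
\end{theorem}

The constants in the introduction are $\cc\equiv\E\HH(0)$ and $\vv\equiv\vv(2,2)$. For $\beta>0$, let $(u^\beta,H^\beta)$ be the corresponding solution with data $(\beta,1,W)$. By Brownian scaling, with $\lambda=\beta^{2/(2k+1)}$,
\begin{equation}\label{eq:beta}
\big(u^\beta(t),\beta H^\beta(t)\big)=\big(\lambda^{1/2}\UU(\lambda t),\lambda\HH(\lambda t)\big),
\end{equation}
where the right side is built from $\lambda^{1/2}W(\cdot/\lambda)$.

\section{Examples}\label{sec:ex}

Let $\FF$ be the class of $f\in C^k[0,1]$ such that $f^{(k)}$ is $A$-Lipschitz with values in $[1/A,A]$. In Sections \ref{ssec:point}--\ref{ssec:loss}, $\mu_i=f(i/n)$ with $f\in\FF$, and all error terms are uniform over $\FF$.

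\subsection{Pointwise theory in $k$-monotone regression}\label{ssec:point}

\begin{theorem}\label{thm:point}
\begin{enumerate}
\item Fix $\zeta\in(0,1/2)$. Let $\zeta n\leq i\leq(1-\zeta)n$ and $1\leq r\leq\zeta N/2$. With probability at least $1-C_\zeta\exp(-r^{2k+1}/C_\zeta)$, we have $|\hat\mu_i-\mu_i|\leq C(r/N)^k$, and each of $[i-rn/N,i]$ and $[i,i+rn/N]$ contains a knot.
\item For $x_0\in(0,1)$ and $i=\lceil nx_0\rceil$, jointly in $0\leq j<k$,
\[
N^{k-j}\,n^j\big(\nabla^j(\hat\mu-\mu)\big)_i\to_d f^{(k)}(x_0)^{(2j+1)/(2k+1)}\,\UU^{(j)}(0).
\]
\end{enumerate}
\end{theorem}

\subsection{Testing in $k$-monotone regression}

Let $\mu_0=(f_0(i/n))_i$ with $f_0\in\FF$, and let $m_{\mu_0}$ and $\sigma^2_{\mu_0}$ be the null mean and variance of $T(Y)$. For a level $\alpha\in(0,1)$, let $\mathcal A$ be $(-\infty,z_\alpha]$ or $[-z_{\alpha/2},z_{\alpha/2}]$, where $z_\alpha$ is the upper normal quantile. Consider the LRT
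\[
\Psi\equiv\mathbf 1\bigg\{\frac{T(Y)-(2k+1)\cc\Lambda_{f_0}}{\sqrt{\vv\Lambda_{f_0}}}\notin\mathcal A\bigg\}.
\]

\begin{theorem}\label{thm:lrt}
\begin{enumerate}
\item We have $\cc>0$ and
\[
m_{\mu_0}=(2k+1)\cc\Lambda_{f_0}+\mathcal O(\log^Cn),\qquad \sigma_{\mu_0}=\sqrt{\vv\Lambda_{f_0}}+\mathcal O(\log^Cn).
\]
Under the null,
\[
d_{\mathrm{TV}}\bigg(\frac{T(Y)-m_{\mu_0}}{\sigma_{\mu_0}},\mathcal N(0,1)\bigg)\leq Cn^{-1/(4k+2)} .
\]
\item As $n\to\infty$,
\[
\sup_{f,f_0\in\FF}\bigg|\E_\mu\Psi-\Prob\bigg(\mathcal N\bigg(\frac{\|\mu-\mu_0\|^2}{\sqrt{\vv\Lambda_{f_0}}},1\bigg)\notin\mathcal A\bigg)\bigg|\to 0 .
\]
In particular, the power tends to one along a sequence in $\FF$ if and only if $\|\mu-\mu_0\|/n^{1/(8k+4)}\to\infty$.
\end{enumerate}
\end{theorem}

At $k=1$ the two exponents would be the $1/6$ and $1/12$ of \cite[Theorem 4.7]{HSS}. Theorem \ref{thm:lrt} is the extension conjectured there. It also identifies the centering and the scale, so that the test can be calibrated from two constants that do not depend on $f_0$. We have no closed form for these constants.

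\subsection{The loss and the number of knots}\label{ssec:loss}

\begin{theorem}\label{thm:loss}
\begin{enumerate}
\item For $1\leq p<2+1/(2k)$,
\begin{align*}
&\sqrt N\bigg(\frac1n\sum_{i=1}^n\big|N^k(\hat\mu_i-\mu_i)\big|^p-\E|\UU(0)|^p\int_0^1(f^{(k)})^{\frac p{2k+1}}\bigg)\\
&\qquad\to_d\mathcal N\bigg(0,\ \vv(p,0)\int_0^1(f^{(k)})^{\frac{2p-2}{2k+1}}\bigg).
\end{align*}
\item $\E\UU(0)^2=(2k-1)\cc$, and
\[
\E\|\hat\mu-\mu\|^2=(2k-1)\cc\Lambda_f+\mathcal O(\log^Cn),\qquad \E\hat d=2k\cc\Lambda_f+\mathcal O(\log^Cn).
\]
Moreover, $\|\hat\mu-\mu\|^2/\hat d=1-1/(2k)+\mathcal O_{\mathbf P}(N^{-1/2})$.
\item The expected number of knots of $(\UU,\HH)$ in a bounded interval is finite. Hence $\UU(t)+t^k/k!$ is a.s.\ a spline of degree $k-1$ with isolated knots.
\end{enumerate}
\end{theorem}

The range of $p$ in (1) is the analogue of the range $p<5/2$ for $k=1$ in \cite{KL}. The restriction comes from the boundary.

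\subsection{Estimation of a $k$-monotone density}

A function on $(0,\infty)$ is $k$-monotone if it equals $\int(y-x)_+^{k-1}\pi(dy)/(k-1)!$ for a nonnegative measure $\pi$. Its knots are the support points of $\pi$. Let $\mathbb G_n$ be the empirical measure of $n$ independent observations from a bounded $k$-monotone density $g_0$, with distribution $G_0$. The MLE maximizes $\int\log g\,d\mathbb G_n$ over $k$-monotone densities. The LSE minimizes $\frac12\int g^2-\int g\,d\mathbb G_n$ over square integrable $k$-monotone functions.

\begin{theorem}\label{thm:density}
Suppose that $g_0$ is $C^k$ near $x_0>0$, with $g_0(x_0)>0$ and $\beta\equiv(-1)^kg_0^{(k)}(x_0)>0$. Let $\hat g$ be the MLE or the LSE.
\begin{enumerate}
\item For each fixed $m$, the distance from $x_0$ to the $m$th knot of $\hat g$ on either side is $\mathcal O_{\mathbf P}(n^{-1/(2k+1)})$.
\item Jointly in $0\leq j<k$,
\[
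n^{\frac{k-j}{2k+1}}\big(\hat g^{(j)}(x_0)-g_0^{(j)}(x_0)\big)\to_d(-1)^j\big(g_0(x_0)^{k-j}\beta^{2j+1}\big)^{\frac1{2k+1}}\UU^{(j)}(0).
\]
For $j=k-1$ either one-sided derivative may be used.
\end{enumerate}
\end{theorem}

These rates match the minimax lower bounds of \cite{BW10}.

\subsection{Testing polynomials versus $k$-monotone alternatives}

The second conjecture of \cite{HSS} has a short separate proof.

\begin{proposition}\label{prop:dim}
For $n>k$, $c\log(en)\leq\delta_{K_k}\leq C\log(en)$.
\end{proposition}

For testing polynomials of degree less than $k$ against $K_k$, \cite[Theorem 3.8]{HSS} bounds the error of the normal approximation by $8(\delta_{K_k}-k)^{-1/2}$. The error is therefore $\mathcal O((\log n)^{-1/2})$, in place of the $\mathcal O((\log\log n)^{-1/2})$ of \cite[Theorem 4.12]{HSS}.

\section{Proofs of results in Section \ref{sec:theory}}\label{sec:pf3}

We use one integration by parts formula. Let $y$ be locally Lipschitz with $y^{(k)}$ a locally finite signed measure. Let $G$ be continuous with $(-1)^kG^{(k)}=z-V'$, where $z$ and $V$ are locally bounded. Then for $\chi\in C_c^\infty$,
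\begin{equation}\label{eq:ibp}
\int\chi G\,dy^{(k)}=\int\chi zy+\int V(\chi y)'+(-1)^k\sum_{j<k}\binom kj\int\chi^{(k-j)}G^{(j)}y ,
\end{equation}
where the left side is the integral against the measure $y^{(k)}$. For smooth $y$ this is Leibniz's rule. The general case follows by mollifying $y$, because $\chi G$ is continuous and $G^{(j)}$ is locally bounded for $j<k$.

\subsection{Proof of Theorem \ref{thm:loc}}

We first work on $I_1$. Write $U=\|u\|_{L^2(I_1)}$, $\mathcal H=\int_{I_1}H$, $\rho=\rho(0,1)$ and $E=E(0,1)=U^2+\mathcal H$.

\emph{Step 1: bounds on $u$.} Fix $\phi\in C_c^\infty(-1,1)$ with $\phi\geq\mathbf 1_{I_{3/4}}$. By (i),
\begin{equation}\label{eq:mass}
\nu(I_{3/4})\leq\int\phi\,d\nu=(-1)^k\int\phi^{(k)}u+\int\phi a\leq C(U+1).
\end{equation}
So $\osc_{I_{3/4}}u^{(k-1)}\leq C(U+1)$, and Lemma \ref{lem:poly}(1) gives
\begin{equation}\label{eq:ubd}
\max_{j<k}\sup_{I_{3/4}}|u^{(j)}|\leq C(U+1).
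\end{equation}
If $I_1$ has no knot, the equality in \eqref{eq:mass} gives $1/A\leq\int\phi a\leq CU$. Hence
\begin{equation}\label{eq:knot}
I_1\text{ contains a knot whenever }U\leq c .
\end{equation}

\emph{Step 2: bounds on $H$.} Divide $I_1$ into intervals $I'$ of equal length $\theta\leq 1$. By (ii), $\osc_{I'}H^{(k-1)}\leq A\theta^{1/2}\|u\|_{L^2(I')}+\rho$. Lemma \ref{lem:poly}(1) gives
\[
\max_{j<k}\sup_{I'}|H^{(j)}|\leq C\theta^{1/2}\|u\|_{L^2(I')}+C_\theta(\mathcal H+\rho).
\]
Taking $\theta=1$ gives the first bound below. Squaring, integrating and summing over $I'$ gives the second:
\begin{equation}\label{eq:Hbd}
\begin{aligned}
\max_{j<k}\sup_{I_1}|H^{(j)}|&\leq C(U+\mathcal H+\rho),\\
\max_{j<k}\|H^{(j)}\|_{L^2(I_1)}&\leq C\theta U+C_\theta(\mathcal H+\rho).
\end{aligned}
\end{equation}
By \eqref{eq:scale}, claim (2) follows from \eqref{eq:mass}--\eqref{eq:Hbd} once $\epsilon_0$ is small.

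\emph{Step 3: from one scale to the next.} Suppose $E\leq 1$, $\rho\leq 1$ and $\eta\leq 1/4$. Fix a smooth $\chi$ with $\mathbf 1_{I_{1/2}}\leq\chi\leq\mathbf 1_{I_{3/4}}$, and normalize $W(0)=0$. Formula \eqref{eq:ibp} with $y=u$ and $G=H$ reads
\[
\int\chi(\omega u^2+aH)=\int\chi H\,d\nu-\int W(\chi u)'-(-1)^k\sum_{j<k}\binom kj\int\chi^{(k-j)}H^{(j)}u .
\]
The first term on the right is at most $C\eta$, by (iii), \eqref{eq:mass} and \eqref{eq:Hbd}. The second is at most $C\rho$, by \eqref{eq:ubd}. The third is at most $C\theta U^2+C_\theta(\mathcal H+\rho)U$, by \eqref{eq:Hbd}. Since $\mathcal HU\leq E^{3/2}$, we obtain
\begin{equation}\label{eq:step}
E(0,1/2)\leq C\theta E+C_\theta\big(E^{3/2}+\rho+\eta\big).
\end{equation}
Choose $\theta$ with $C\theta\leq 1/4$. Then choose $\epsilon_0$ with $C_\theta\epsilon_0^{1/2}\leq 1/4$, and $c_0$ with $C_\theta c_0\leq 1/4$. If $E\leq\epsilon\leq\epsilon_0$ and $\rho,\eta\leq c_0\epsilon$, then \eqref{eq:step} gives $E(0,1/2)\leq\epsilon$.

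\emph{Step 4: iteration.} Let $R_m=2^{-m}R_0$. By Step 3, \eqref{eq:scale} and induction, $E(x,R_m)\leq\epsilon$ whenever $R_m\geq r$. For $R_{m+1}<R\leq R_m$ we have $E(x,R)\leq 2^{2k+1}E(x,R_m)$. This proves (1). \qed

\subsection{Proof of Theorem \ref{thm:stab}}

By \eqref{eq:scale} we may take $x=0$ and $r=1$. Put $w=u_1-u_2$, $G=H_1-H_2$ and $V=W_1-W_2$, normalized by $V(0)=0$. Let $\Delta=\sup_I|a_1-a_2|$ and $\kappa=\osc_IV+\eta$.

By Theorem \ref{thm:loc}(2), on $I$ the functions $u_i$, $u_i'$ and $H_i^{(j)}$, $j<k$, are bounded by $C$. Moreover, $\nu_i$ has mass at most $C$ per unit interval, and $H_i\leq C\eta$ at the knots of the $i$th solution. The claim is therefore trivial if $\kappa>1$ or $M<4k$. Decreasing $M$, we may assume that $\kappa\leq 1$ and that $M$ is a multiple of $4k$.

\emph{Step 1: a Poincar\'e inequality.} Every interval of length $2$ in $I_M$ contains a knot of the first solution, where $G\leq C\eta$, and a knot of the second, where $G\geq-C\eta$. It thus contains a point where $|G|\leq C\eta$. Also $(-1)^kG^{(k)}=w-V'$. Tile $I_M$ by blocks $B$ of length $4k$. Lemma \ref{lem:poly}(2) gives
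\begin{equation}\label{eq:poin}
\max_{j<k}\sup_B|G^{(j)}|\leq C\big(\|w\|_{L^2(B)}+\kappa\big).
\end{equation}
For $\theta\in(0,1)$ let $\phi(t)=1/\cosh(\theta t)$ and $Q=\int_{I_M}\phi w^2$. The weight $\phi$ varies by a bounded factor on each block, so
\begin{equation}\label{eq:poin2}
\max_{j<k}\int_{I_M}\phi\,(G^{(j)})^2\leq CQ+C_\theta\kappa^2 ,
\end{equation}
with $C$ independent of $\theta$. Also $|\phi^{(j)}|\leq C\theta\phi$ for $1\leq j\leq k$.

\emph{Step 2: the energy estimate.} Let $\chi=\phi\psi$, where $\psi$ is smooth, $\mathbf 1_{I_M}\leq\psi\leq\mathbf 1_{I_{M+1}}$, and the first $k$ derivatives of $\psi$ are bounded by $C$. By \eqref{eq:ibp},
\begin{align*}
\int\chi w^2={}&\int\chi G\,d(\nu_1-\nu_2)-\int V(\chi w)'\\
&-\int\chi G(a_1-a_2)-(-1)^k\sum_{j<k}\binom kj\int\chi^{(k-j)}G^{(j)}w .
\end{align*}
Since $H_i\geq 0$ and $\nu_i\geq 0$, the first term is at most $\sum_i\int\chi H_i\,d\nu_i\leq C_\theta\eta$. The second is at most $C_\theta\kappa$. In the last two terms, the region outside $I_M$ contributes at most $Ce^{-\theta M}$. The region $I_M$ contributes at most
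\[
C_\theta\Delta^2+C\theta\int_{I_M}\phi\Big(w^2+\sum_{j<k}(G^{(j)})^2\Big).
\]
With \eqref{eq:poin2} we get $Q\leq C\theta Q+C_\theta(e^{-\theta M}+\Delta^2+\kappa)$. Choose $\theta$ with $C\theta\leq 1/2$. This bounds $Q$, and \eqref{eq:poin2} then bounds $\int_{I_1}G^2$. \qed

\subsection{From sequences to splines}\label{ssec:embed}

We now put the regression problem in the form of Definition \ref{def:sol}. This will also give the existence claim in Theorem \ref{thm:limit}. Let $f\in\FF$, and set $\tau=N/n=N^{-2k}$ and $t_i=i\tau$. Note that $\tau^{-k-1/2}=n^k$. Realize the noise as $\xi_i=\tau^{-1/2}(W(t_i)-W(t_{i-1}))$ for a Brownian motion $W$. With $v$ and $h$ as in Section \ref{sec:prelim}, let
\[
u_i=\tau^{-1/2}v_i,\qquad H_i=\tau^{k-1/2}h_i,\qquad a_i=n^k(\nabla^k\mu)_i .
\]
Then $a_i$ is a value of $f^{(k)}$ on $[i/n,(i+k)/n]$, and
\[
\tau\sum_iu_i^2=\|v\|^2,\qquad \tau\sum_ia_iH_i=\ip{h}{\nabla^k\mu}.
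\]
Define
\begin{align*}
u(t)&=\sum_iu_iB_{k+1}(t/\tau-i), & H(t)&=\sum_iH_iB_{2k+1}(t/\tau-i-k/2),\\
a(t)&=\sum_ia_iB_1(t/\tau-i-k/2), & W_n(t)&=\sum_iW(t_i)B_{k+2}(t/\tau-i-1/2).
\end{align*}
For large $n$, \emph{$(u,H)$ is a $C\tau$-solution on $[1,N-1]$ with data $(a,1,W_n)$.} Indeed, by \eqref{eq:spl}, $\nu$ has density $n^k(\nabla^k\hat\mu)_i$ on the cell $|t/\tau-i-k/2|\leq 1/2$, which gives (i). Condition (ii) follows from \eqref{eq:kkt}, \eqref{eq:spl} and the identity $((\nabla^k)^\top h)_j=(-1)^k(\nabla^kh)_{j-k}$. Condition (iii) follows from \eqref{eq:spl2}, because $H_i=0$ when $i$ is a knot.

Next we bound the noise. The value $W_n(t)$ is an average of values of $W$ within distance $(k+3)\tau$ of $t$. Let $c_1=2^{-k-1}c_0\epsilon_0$. A union bound over a unit grid and dyadic radii gives, for $r\geq 1/4$ and $S\geq 0$,
\begin{equation}\label{eq:BM}
\begin{aligned}
&\Prob\big(\osc_{I_R(y)}W>c_1R^{k+1}\text{ for some }y\in I_S(x),\ R\geq r\big)\\
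&\qquad\leq C(1+S)e^{-cr^{2k+1}} .
\end{aligned}
\end{equation}
Outside this event, $\rho(y,R)\leq c_0\epsilon_0$ for all such $y$ and $R$, both for $W$ and, when $n$ is large, for $W_n$.

Finally we need a crude bound at the top scale. Let $Z$ be the supremum of $\ip{\xi}{z}$ over all $z$ with $\|z\|\leq 1$ that are supported on an initial or terminal segment of $\{1,\dots,n\}$, and on that segment either satisfy $\nabla^kz\geq 0$ or are polynomials of degree at most $k$. By Lemma \ref{lem:quoted}(1), Gaussian concentration and a union bound,
\begin{equation}\label{eq:Z}
\Prob\big(Z>C\sqrt{\log n}+s\big)\leq e^{-s^2/2},\qquad s\geq 0 .
\end{equation}
Suppose $z\in\R^b$ satisfies $\nabla^kz\geq-An^{-k}$, and let $P_i=A(i/n)^k/k!$ for $i\leq b$. Then $\nabla^k(z+P)\geq 0$ and $\|P\|\leq C(b\tau)^{k+1/2}$, so
\begin{equation}\label{eq:crude}
\sum_{i\leq b}\xi_iz_i\leq Z\big(\|z\|+C(b\tau)^{k+1/2}\big).
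\end{equation}
Taking $z=v$ and using \eqref{eq:Tid},
\begin{equation}\label{eq:top}
\|v\|^2+\ip{h}{\nabla^k\mu}\leq C\big(Z^2+ZN^{k+1/2}\big).
\end{equation}
By Jensen's inequality, the integral of $u^2+H$ over an interval is at most $A$ times the part of the left side of \eqref{eq:top} that comes from indices with $t_i$ within $C\tau$ of that interval.

\subsection{Proof of Theorem \ref{thm:limit}}

\emph{Uniqueness.} Almost surely $|W(t)|\leq C_W(1+|t|)$. For $|x|\leq 2r^2$ and $R\geq r\geq 1$ this gives $\rho(x,R)\leq C\,C_WR^{1-k}$, which is small for large $r$. Given two solutions as in (1), Theorem \ref{thm:loc}(1) with $R_0$ large shows that every point of $I_{2r^2}$ is regular at scale $r$ for both. Theorem \ref{thm:stab} with $M=r$ bounds their squared $L^2(I_r)$ distance by $Cr^{4k+1}e^{-cr}$. Let $r\to\infty$.

\emph{Existence.} Apply Section \ref{ssec:embed} to $f(x)=x^k/k!$ and the increments of $W(\cdot-N/2)$, and move the point $N/2$ to the origin. This gives $C\tau$-solutions with $a\equiv 1$ whose noise converges to $W$ locally uniformly. By \eqref{eq:Z}, \eqref{eq:top} and the Borel--Cantelli lemma, their energies satisfy $E(0,N/4)\to 0$ a.s. By Theorem \ref{thm:loc}(1), for each $\epsilon\leq\epsilon_0$ there is a finite random $r(\epsilon)$ such that $E(0,R)\leq 2^{2k+1}\epsilon$ for $r(\epsilon)\leq R\leq N/4$ and all large $n$.

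By Theorem \ref{thm:loc}(2), the solutions are locally uniformly bounded and Lipschitz. Any subsequential limit satisfies (i), (ii) and $E(0,R)\to 0$. Each of its knots is a limit of knots, so the limit is exact. By uniqueness the whole sequence converges, which gives measurability. Uniqueness also shows that shifting $W$ shifts the solution, which gives stationarity.

The moment bounds and claim (2) are contained in the next lemma.

\begin{lemma}\label{lem:decay}
Let $(u_i,H_i)$, $i=1,2$, be random exact solutions on $\R$ with data $(a_i,1,W_i)$, where each $W_i$ is a Brownian motion. Suppose $E(0,R)\to 0$ a.s.\ for both. Put $F_i=|u_i|^p+qa_iH_i$, and let $m\geq 1$.
\begin{enumerate}
\item $\E\sup_{I_1(x)}(|u_i|+H_i)^m\leq C$ for all $x$.
\item Let $R\geq 1$. Suppose that on $I_R(x)$ the difference $W_1-W_2$ is constant and $|a_1-a_2|\leq\Delta$. Then the $L^m(\Prob)$ norm of
\[
\int_{I_1(x)}\big(|u_1-u_2|+|H_1-H_2|+|F_1-F_2|\big)
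\]
is at most $Ce^{-c\sqrt R}+CR^C\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:BM} and Theorem \ref{thm:loc}(1), all points of $I_S(x)$ are regular at scale $r$ with probability at least $1-C(1+S)e^{-cr^{2k+1}}$. Claim (1) follows from Theorem \ref{thm:loc}(2). For (2) we may assume $R\geq 4$. Take $S=R$, $r=\sqrt R$ and $M=r/2$. Apply Theorem \ref{thm:stab} on the event of regularity, and use (1) and H\"older's inequality on its complement. The term $|F_1-F_2|$ is reduced to the other two and $\Delta$ by (1) and H\"older's inequality.
\end{proof}

\emph{Proof of (3).} Let $F=|\UU|^p+q\HH$. Resample the increments of $W$ outside $I_R(j)$ and apply Jensen's inequality. Lemma \ref{lem:decay} shows that $\int_j^{j+1}F$ is within $Ce^{-c\sqrt R}$ in $L^m(\Prob)$ of its conditional expectation given the increments on $I_R(j)$. These integrals therefore have summable covariances, and $\vv(p,q)$ exists and is finite.

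For positivity, fix a nonzero $\phi\in C_c^\infty(-1,1)$ with $|\phi^{(k)}|\leq 1/2$. For $s\geq 1$ and $I_s(x)\subset[0,b]$, let $\varphi(t)=s^k\phi((t-x)/s)$. Let $(\widetilde\UU,\widetilde\HH)$ and $\widetilde F$ be built from $W+\int_0^\cdot\varphi$; they are well defined by the Cameron--Martin theorem. Then $(\widetilde\UU-\varphi,\widetilde\HH)$ is an exact solution with data $(1+\varphi^{(k)},1,W)$, so Lemma \ref{lem:decay} applies to it and to $(\UU,\HH)$. Part (2) gives $\E\int_{\R\setminus I_s(x)}|\widetilde F-F|\leq C$. On $I_s(x)$ we use part (1) and $\widetilde F\geq 2^{1-p}|\varphi|^p-|\widetilde\UU-\varphi|^p$. Together these give
\[
\E\int_0^b\widetilde F-\E\int_0^bF\geq cs^{kp+1}-Cs\geq 1
\]
for a large fixed $s$. The left side is the covariance of $\int_0^bF$ with $\exp(\int\varphi\,dW-\frac12\int\varphi^2)$. For $\lfloor b/(2s)\rfloor$ non-overlapping intervals $I_s(x)$, these exponentials are independent, with a common finite variance. Bessel's inequality gives $\var\int_0^bF\geq cb$ for $b\geq 2s$. \qed

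\section{Proofs of results in Section \ref{sec:ex}}\label{sec:pf4}

Until Section \ref{ssec:pfdens} we use the notation of Section \ref{ssec:embed}, write $\ell=\log n$, and take $n$ large.

\subsection{The boundary and a strong approximation}

Let $\Omega_n$ be the event on which:
\begin{itemize}
\item $Z\leq\ell$;
\item $\osc_{I_R(x)}W\leq c_1R^{k+1}$ for all $x\in[0,N]$ and $R\geq\ell$;
\item $|W_n-W|\leq\ell\tau^{1/2}$ on $[0,N]$.
\end{itemize}
By \eqref{eq:Z}, \eqref{eq:BM} and a union bound for the increments of $W$, $\Prob(\Omega_n^c)\leq Ce^{-c\ell^2}$.

\begin{lemma}\label{lem:bdry}
On $\Omega_n$, every $x\in[\ell^3,N-\ell^3]$ is regular at scale $\ell$ for $(u,H)$. The indices with $t_i\notin[2\ell^4,N-2\ell^4]$ contribute at most $\ell^C$ to $\|v\|^2+\ip{h}{\nabla^k\mu}$.
\end{lemma}
\begin{proof}
We treat the left end. The right end is the same, as $z_i\mapsto(-1)^kz_{n+1-i}$ preserves $K_k$. Put
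\[
\mathcal E(R)=\sum_{i\leq R/\tau}v_i^2+\sum_{i\leq R/\tau-k}h_i(\nabla^k\mu)_i .
\]
By \eqref{eq:top}, $\mathcal E(N)\leq N^{2k}$. We claim that if $\ell^3\leq R\leq N$ and $\mathcal E(R)\leq R^{2k}$, then all points of $[R/4,3R/4]$ are regular at scale $\ell$, and $\mathcal E(R/2)\leq(R/2)^{2k}$. The lemma follows by induction over $R=2^{-m}N$.

For $x\in[R/4,3R/4]$ we have $E(x,R/8)\leq C/R\leq\epsilon_0$, so Theorem \ref{thm:loc}(1) gives regularity. Let $b=\lfloor R/(2\tau)\rfloor$, and let $Q\in\R^b$ be the polynomial sequence of degree less than $k$ that agrees with $v$ at $b-k+1,\dots,b$. By regularity and \eqref{eq:spl},
\[
|(\nabla^jv)_{b-k+1}|\leq C\tau^{j+1/2}\ell^{k-j},\qquad j<k .
\]
Newton's interpolation formula then gives $\|Q\|\leq C\ell R^{k-1/2}$.

Let $z_i=v_i-Q_i$ for $i\leq b$, and $z_i=0$ otherwise. Then $(\nabla^kz)_i$ equals $(\nabla^kv)_i$ for $i\leq b-k$ and vanishes for larger $i$. Pairing \eqref{eq:kkt} with $z$ gives
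\[
\mathcal E(R/2)=\ip{\xi}{z}+\sum_{i\leq b}v_iQ_i .
\]
By \eqref{eq:crude} and the Cauchy--Schwarz inequality,
\[
\mathcal E(R/2)\leq C\big(Z^2+ZR^{k+1/2}+\|Q\|^2\big)\leq C\ell^2R^{2k-1}\leq(R/2)^{2k}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:strong}
Let $x\in[\ell^4,N-\ell^4]$ and $\beta=f^{(k)}(x/N)$. Almost surely on $\Omega_n$,
\[
\|u-u^\beta\|_{L^2(I_1(x))}+\|H-H^\beta\|_{L^2(I_1(x))}\leq\ell^C/N ,
\]
and $u,u',H,H',u^\beta,H^\beta$ are bounded by $\ell^C$ on $I_2(x)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:bdry} and Theorem \ref{thm:loc}(1), every point of $I_{2\ell^3}(x)$ is regular at scale $\ell$ for both solutions. This gives the second claim. On that interval $|a-\beta|\leq C\ell^3/N$ and $|W_n-W|\leq\ell N^{-k}\leq\ell N^{-2}$. Apply Theorem \ref{thm:stab} with $r=\ell$ and $M=\ell^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:point}}

(1) Apply Theorem \ref{thm:loc} at the points $t_i$ and $t_i\pm r/2$, with top scale $R_0=\zeta N/2$ and bottom scale $r/4$. By \eqref{eq:Z} and \eqref{eq:top}, the energy hypothesis fails with probability at most $C_\zeta e^{-n/C_\zeta}$, and $n\geq r^{2k+1}$. By \eqref{eq:BM}, the noise hypothesis fails with probability at most $Ce^{-cr^{2k+1}}$. Otherwise all three points are regular at scale $r/4$. This gives the two knots, and $|u_i|\leq Cr^k$ by \eqref{eq:spl}.

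(2) We first record a deterministic fact. Suppose $y_n\to y$ in $L^2(I_1)$, $y_n^{(k)}\geq-A$, and $y^{(k)}$ has no atom at $0$. Then
\begin{equation}\label{eq:der}
y_n^{(j)}(s_n)\to y^{(j)}(0)\qquad\text{for all }j<k\text{ and }s_n\to 0 .
\end{equation}
Indeed, by \eqref{eq:ubd} the functions $y_n^{(j)}$, $j\leq k-2$, are bounded and equi-Lipschitz on $I_{3/4}$. The functions $y_n^{(k-1)}(t)+At$ are nondecreasing and converge as distributions to a function continuous at $0$.

By Proposition \ref{prop:strong} and \eqref{eq:beta}, $u(t_i+\cdot)$ converges in law in $L^2(I_1)$ to $\lambda^{1/2}\UU(\lambda\,\cdot)$, where $\lambda=f^{(k)}(x_0)^{2/(2k+1)}$. By stationarity, $\UU^{(k)}$ a.s.\ has no atom at $0$. Skorokhod's representation and \eqref{eq:der} give the joint convergence of $u^{(j)}(t_i+j\tau/2)$, $j<k$. The quantity in the theorem is the $i$th B-spline coefficient of $u^{(j)}$. It equals $u^{(j)}(t_i+j\tau/2)$ for $j=k-1$. For $j\leq k-2$ it differs from this value by $\mathcal O_{\mathbf P}(\tau)$, by \eqref{eq:spl2}. \qed

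\subsection{Additive functionals}

\begin{proposition}\label{prop:clt}
Suppose that either $q=0$ and $1\leq p<2+1/(2k)$, or $p=2$ and $q\in\{1,2\}$. Let
\[
S=\tau\sum_i|u_i|^p+q\ip{h}{\nabla^k\mu},\qquad \lambda(x)=f^{(k)}(x)^{2/(2k+1)} .
\]
With $b_n=\ell^C(1+N^{k(p-2)})$, which is $o(\sqrt N)$,
\begin{align*}
\E S&=N\,\E\big(|\UU(0)|^p+q\HH(0)\big)\int_0^1\lambda^{p/2}+\mathcal O(b_n),\\
\sqrt{\var S}&=\Big(N\vv(p,q)\int_0^1\lambda^{p-1}\Big)^{1/2}+\mathcal O(b_n).
\end{align*}
Moreover, $(S-\E S)/\sqrt{\var S}\to_d\mathcal N(0,1)$.
\end{proposition}
\begin{proof}
Let $F^\beta=|u^\beta|^p+q\beta H^\beta$. For integers $j\in[\ell^4,N-\ell^4]$, put $\beta_j=f^{(k)}(j/N)$ and $X_j=\int_j^{j+1}F^{\beta_j}$.

\emph{Approximation.} On $\Omega_n$, by \eqref{eq:spl2} and Proposition \ref{prop:strong}, the part of $S$ with $t_i\in(j,j+1]$ differs from $X_j$ by at most $\ell^C/N$. The remaining indices contribute $\mathcal O(b_n)$, by Lemma \ref{lem:bdry}. Here we use H\"older's inequality for $p\leq 2$, and $\tau\sum|u_i|^p\leq\tau^{1-p/2}(\tau\sum u_i^2)^{p/2}$ for $p>2$. By \eqref{eq:Tid}, $\|v\|^2+\ip{h}{\nabla^k\mu}\leq\|\xi\|^2$. So the fourth moments of $S$ and $\sum X_j$ grow at most polynomially in $n$, and the contribution of $\Omega_n^c$ is negligible. Hence
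\begin{equation}\label{eq:SX}
\Big\|S-\sum_jX_j\Big\|_{L^2(\Prob)}=\mathcal O(b_n).
\end{equation}

\emph{Mean.} By \eqref{eq:beta}, $\E X_j=\lambda(j/N)^{p/2}\,\E F^1(0)$. Since $\lambda$ is Lipschitz, summing gives the formula for $\E S$.

\emph{Variance.} As in the proof of Theorem \ref{thm:limit}(3), $|\cov(X_i,X_j)|\leq Ce^{-c\sqrt{|i-j|}}$. The same bound holds with $X_j$ replaced by $X_j^{(i)}=\int_j^{j+1}F^{\beta_i}$. For $|i-j|\leq\ell^3$, Lemma \ref{lem:decay}(2) with $R=\ell^3$ gives $\|X_j-X_j^{(i)}\|_{L^2(\Prob)}\leq\ell^C/N$. By stationarity and \eqref{eq:beta},
\[
\sum_{j\in\mathbb Z}\cov\big(X_i,X_j^{(i)}\big)=\lambda(i/N)^{p-1}\vv(p,q).
\]
Therefore $\var\sum X_j=N\vv(p,q)\int\lambda^{p-1}+\mathcal O(\ell^C)$. With \eqref{eq:SX} this gives the second formula.

\emph{Normality.} Let $X_j'$ be the conditional expectation of $X_j-\E X_j$ given the increments of $W$ on $I_{\ell^3}(j)$. By Lemma \ref{lem:decay}, $\sum(X_j-\E X_j-X_j')\to 0$ in $L^2(\Prob)$. The $X_j'$ have bounded fourth moments and dependency neighborhoods of size $D\leq C\ell^3$. By \cite[Section 3]{Ross}, with $s^2=\var\sum X_j'$, the Wasserstein distance between $\sum X_j'/s$ and $\mathcal N(0,1)$ is at most
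\[
\frac{CD^2}{s^3}\sum_j\E|X_j'|^3+\frac{CD^{3/2}}{s^2}\Big(\sum_j\E|X_j'|^4\Big)^{1/2} .
\]
Since $\vv(p,q)>0$, we have $s^2\geq cN$, so the bound tends to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loss}}

Claim (1) is Proposition \ref{prop:clt} with $q=0$.

(2) Let $\mathfrak r=\E\UU(0)^2$. Take $f(x)=x^k/k!$ and $\gamma\in[1/2,2]$, and let $v,h$ refer to the mean $\mu$. If $\gamma\mu+z\in K_k$, then $\ip{h}{\nabla^k(z+\gamma\mu)}\geq 0$. Since $\xi+(\nabla^k)^\top h=v$,
\[
2\ip{\xi}{z}-\|z\|^2\leq 2\ip{v}{z}-\|z\|^2+2\gamma\ip{h}{\nabla^k\mu}\leq\|v\|^2+2\gamma\ip{h}{\nabla^k\mu}.
\]
The maximum of the left side over such $z$ is $T_{\gamma\mu}$, computed with the same noise. Take expectations, divide by $N$ and apply Proposition \ref{prop:clt}. This gives
\[
\gamma^{2/(2k+1)}(\mathfrak r+2\cc)\leq\mathfrak r+2\gamma\cc ,
\]
with equality at $\gamma=1$. The derivatives at $\gamma=1$ must agree, so $\mathfrak r=(2k-1)\cc$. If $\cc$ were zero, then $\UU$ and $\HH$ would vanish, contradicting $\vv>0$.

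The two expansions now follow from Proposition \ref{prop:clt} with $p=2$ and $q=0,1$, together with \eqref{eq:Tid} and Lemma \ref{lem:quoted}(3). The same results show that $\|v\|^2$ and $\hat d$ have variance $\mathcal O(N)$. This gives the claim on their ratio.

(3) Take $f(x)=x^k/k!$. Since $\E\hat d\leq CN$, there is $x_n\in[N/4,3N/4]$ such that the expected number of knots $i$ with $t_i\in I_2(x_n)$ is at most $C$. Realize the noise so that $W(x_n+\cdot)-W(x_n)$ does not depend on $n$. By Proposition \ref{prop:strong} and the Borel--Cantelli lemma, $u(x_n+\cdot)\to\UU$ in $L^2(I_1)$ a.s. The measures $\nu$ then converge as distributions on $(-1,1)$. So if the limit has $m$ distinct knots there, $\hat\mu$ eventually has at least $m$ knots with $t_i\in I_2(x_n)$. Fatou's lemma and stationarity finish the proof. \qed

\subsection{Proof of Theorem \ref{thm:lrt}}

(1) By \eqref{eq:Tid}, the null LRS is the functional $S$ with $p=q=2$. The expansions follow from Proposition \ref{prop:clt} and Theorem \ref{thm:loss}(2), in whose proof we saw that $\cc>0$. Thus $\E\|v\|^2\leq CN$ and $\sigma_{\mu_0}^2\geq cN$. Lemma \ref{lem:quoted}(2) gives the bound $CN^{-1/2}$.

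(2) Let $D=\|\mu-\mu_0\|^2$ and $s=\sup|f^{(k)}-f_0^{(k)}|$. The function $f^{(k)}-f_0^{(k)}$ has constant sign and modulus at least $s/2$ on an interval of length $s/(4A)$. If $ns\geq C$, this interval contains $(k+1)m$ consecutive design points with $m\geq cns$. They support $m$ differences of $f-f_0$ of order $k$ and step $m/n$, on disjoint sets of points, each of modulus at least $(s/2)(m/n)^k$. Hence $D\geq cns^{2k+3}$. In all cases,
\begin{equation}\label{eq:dLam}
|\Lambda_f-\Lambda_{f_0}|\leq CNs\leq C+C(N^2D)^{1/(2k+3)}\leq C\big(D+\sqrt N\big)^{5/7}.
\end{equation}

Under $\mu$ we have $T(Y)=T_\mu+D+2\ip{\xi}{\mu-\mu_0}$. By (1) applied to $f$, and \eqref{eq:dLam},
\[
T(Y)-(2k+1)\cc\Lambda_{f_0}=\sqrt{\vv\Lambda_f}\,\chi_n+D+o_{\mathbf P}\big(D+\sqrt N\big),
\]
where $\chi_n\to_d\mathcal N(0,1)$. This holds along any sequence of pairs in $\FF$. Passing to a subsequence, assume that $D/\sqrt{\vv\Lambda_{f_0}}$ has a limit in $[0,\infty]$. If it is finite, then $\Lambda_f/\Lambda_{f_0}\to 1$ by \eqref{eq:dLam}, and the claim follows. If it is infinite, both probabilities in the statement tend to one. \qed

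\subsection{Proof of Theorem \ref{thm:density}}\label{ssec:pfdens}

We use the following results of \cite{BW10}. Both estimators exist, have finitely many knots, and converge a.s.\ to $g_0$ uniformly on compact subsets of $(0,\infty)$. Moreover, the function
\[
\mathsf H(y)=\int_0^y\frac{(y-x)^{k-1}}{(k-1)!}\,\mathsf w(x)\big(\hat g(x)\,dx-\mathbb G_n(dx)\big)
\]
is nonnegative and vanishes at the knots. Here $\mathsf w=1$ for the LSE, and $\mathsf w=g_0(x_0)/\hat g$ for the MLE, with $\mathsf w\hat g$ read as $g_0(x_0)$.

\emph{The solution.} Put
\begin{gather*}
u(t)=(\hat g-g_0)(x_0-t),\qquad H(t)=\mathsf H(x_0-t),\\
a(t)=(-1)^kg_0^{(k)}(x_0-t),\qquad \omega(t)=\mathsf w(x_0-t).
\end{gather*}
Let $W_n^0(t)$ be the oriented mass that $\mathbb G_n-G_0$ gives to $(x_0-t,x_0]$, and let $W_n=\int_0^\cdot\omega\,dW_n^0$. For a small fixed $R_0$ and a suitable $A$, with probability tending to one $(u,H)$ is an exact solution on $I_{3R_0}$ with data $(a,\omega,W_n)$. As $\omega$ is monotone and bounded, integration by parts gives $\osc_IW_n\leq C\osc_IW_n^0$ on every subinterval $I$.

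\emph{The top scale.} Both $u$ and $W_n$ tend to zero uniformly on $I_{2R_0}$. By \eqref{eq:knot} and \eqref{eq:scale}, every fixed subinterval eventually contains a knot. Lemma \ref{lem:poly}(2) then gives $H\to 0$ uniformly on $I_{2R_0}$. Thus $E(0,2R_0)\to 0$ in probability.

\emph{Localization.} Apply \eqref{eq:scale} with $x=0$ and $R=1/N$, keeping the same letters. The maximal inequality for the class of intervals \cite[Theorem 2.14.1]{vdVW} gives $\E(\osc_{I_R(x)}W_n^0)^2\leq CR$ whenever $I_R(x)\subset I_{3NR_0}$. Fix $r\geq 1$. Use Chebyshev's inequality for dyadic radii and for $x$ in a grid of spacing $r$ in $I_{2r^2}$. With Theorem \ref{thm:loc}(1), this shows that every point of $I_{2r^2}$ is regular at scale $r$, with $\rho\leq c_0\epsilon_0$, on an event of probability at least $1-Cr^{-2k}-o(1)$. On this event every subinterval of $I_{2r^2}$ of length $2r$ contains a knot. This proves (1).

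\emph{The limit.} The local empirical process $W_n^0$ converges weakly on compact sets to $\varsigma W$, where $\varsigma^2=g_0(x_0)$ \cite[Section 2.11.3]{vdVW}. Enlarging the probability space, choose for each $n$ a Brownian motion $W$ such that $W_n^0-\varsigma W\to 0$ in probability, locally uniformly.

On compact sets, $a\to\beta$ and $\omega\to 1$ uniformly in probability, and $u$ is bounded in probability. We may therefore regard $(u,H)$ as an exact solution with weight $1$ and noise
\[
W_n+\int_0^\cdot(1-\omega)u=\varsigma W+o_{\mathbf P}(1).
\]
This change preserves regularity on $I_{2r^2}$ with probability tending to one. Compare $(u,H)$ with $\varsigma(u^{\beta/\varsigma},H^{\beta/\varsigma})$, which has data $(\beta,1,\varsigma W)$ and satisfies the same regularity estimate. Theorem \ref{thm:stab} with $M=r$ bounds their squared $L^2(I_1)$ distance by $Cr^{4k+1}(e^{-cr}+o_{\mathbf P}(1))$, with probability at least $1-Cr^{-2k}-o(1)$. Let $n\to\infty$ and then $r\to\infty$. We conclude that $u$ converges in law to $\varsigma u^{\beta/\varsigma}$ in $L^2(I_1)$. Claim (2) follows from \eqref{eq:der}, \eqref{eq:beta} and
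\[
\varsigma(\beta/\varsigma)^{(2j+1)/(2k+1)}=\big(g_0(x_0)^{k-j}\beta^{2j+1}\big)^{1/(2k+1)} .
\]
The sign $(-1)^j$ comes from the reflection $x=x_0-t/N$. \qed

\subsection{Proof of Proposition \ref{prop:dim}}

The upper bound is Lemma \ref{lem:quoted}(1). For $0\leq j\leq\log_2n$, let $z_j$ be the $k$-fold cumulative sum of the coordinate vector at position $n-2^j+1$, normalized to unit length. Then $z_j\in K_k$, it has $2^j$ nonzero entries, and these are at most $C2^{-j/2}$. So $0\leq\ip{z_i}{z_j}\leq C2^{-|i-j|/2}$, and the Gram matrix has operator norm at most $C$.

Put $s_j=\ip{\xi}{z_j}_+$ and $z=\sum_js_jz_j\in K_k$. Then $\ip{\xi}{z}=\sum s_j^2$ and $\|z\|^2\leq C\sum s_j^2$. Since $\ip{\xi}{z}\leq\|\Pi_{K_k}(\xi)\|\,\|z\|$, we get $\|\Pi_{K_k}(\xi)\|^2\geq c\sum s_j^2$. Take expectations and use $\E s_j^2=1/2$. \qed

\begin{thebibliography}{GJW01b}

\bibitem[AS16]{AS} S.~N. Armstrong and C.~K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

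\bibitem[Ber86]{Ber} F.~Bernis, \emph{Finite speed of propagation and asymptotic rates for some nonlinear higher order parabolic equations with absorption}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{104} (1986).

\bibitem[BFW13]{BFW} F.~Balabdaoui, S.~Foucart, and J.~A. Wellner, \emph{On the Hermite spline conjecture and its connection to $k$-monotone densities}, arXiv preprint (2013).

\bibitem[BW07]{BW07} F.~Balabdaoui and J.~A. Wellner, \emph{Estimation of a $k$-monotone density: limit distribution theory and the spline connection}, Ann. Statist. \textbf{35} (2007).

\bibitem[BW10]{BW10} F.~Balabdaoui and J.~A. Wellner, \emph{Estimation of a $k$-monotone density: characterizations, consistency and minimax lower bounds}, Stat. Neerl. \textbf{64} (2010).

\bibitem[BZ21]{BZ} P.~C. Bellec and C.-H. Zhang, \emph{Second-order Stein: SURE for SURE and other applications in high-dimensional inference}, Ann. Statist. \textbf{49} (2021).

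\bibitem[dB01]{dB} C.~de Boor, \emph{A practical guide to splines}, revised ed., Springer, 2001.

\bibitem[DFJ04]{DFJ} L.~D\"umbgen, S.~Freitag, and G.~Jongbloed, \emph{Consistency of concave regression with an application to current-status data}, Math. Methods Statist. \textbf{13} (2004).

\bibitem[Dur07]{Dur} C.~Durot, \emph{On the $\mathbb L_p$-error of monotonicity constrained estimators}, Ann. Statist. \textbf{35} (2007).

\bibitem[GHL99]{GHL} P.~Groeneboom, G.~Hooghiemstra, and H.~P. Lopuha\"a, \emph{Asymptotic normality of the $L_1$ error of the Grenander estimator}, Ann. Statist. \textbf{27} (1999).

\bibitem[GJW01a]{GJWa} P.~Groeneboom, G.~Jongbloed, and J.~A. Wellner, \emph{A canonical process for estimation of convex functions: the ``invelope'' of integrated Brownian motion $+t^4$}, Ann. Statist. \textbf{29} (2001).

\bibitem[GJW01b]{GJWb} P.~Groeneboom, G.~Jongbloed, and J.~A. Wellner, \emph{Estimation of a convex function: characterizations and asymptotic theory}, Ann. Statist. \textbf{29} (2001).

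\bibitem[Gro11]{Gro} P.~Groeneboom, \emph{Vertices of the least concave majorant of Brownian motion with parabolic drift}, Electron. J. Probab. \textbf{16} (2011).

\bibitem[GW09]{GW} F.~Gao and J.~A. Wellner, \emph{On the rate of convergence of the maximum likelihood estimator of a $k$-monotone density}, Sci. China Ser. A \textbf{52} (2009).

\bibitem[HSS22]{HSS} Q.~Han, B.~Sen, and Y.~Shen, \emph{High dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints}, Ann. Statist. \textbf{50} (2022). Numbering follows arXiv:2010.03145.

\bibitem[KL05]{KL} V.~N. Kulikov and H.~P. Lopuha\"a, \emph{Asymptotic normality of the $L_k$-error of the Grenander estimator}, Ann. Statist. \textbf{33} (2005).

\bibitem[Mam91]{Mam} E.~Mammen, \emph{Nonparametric regression under qualitative smoothness assumptions}, Ann. Statist. \textbf{19} (1991).

\bibitem[MW00]{MW} M.~Meyer and M.~Woodroofe, \emph{On the degrees of freedom in shape-restricted regression}, Ann. Statist. \textbf{28} (2000).

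\bibitem[Ros11]{Ross} N.~Ross, \emph{Fundamentals of Stein's method}, Probab. Surv. \textbf{8} (2011).

\bibitem[Sup26]{Sup} \emph{Sup-norm convergence rates of nonparametric least squares estimators via local perturbations}, arXiv:2612.09358 (2026).

\bibitem[Tou65]{Tou} R.~A. Toupin, \emph{Saint-Venant's principle}, Arch. Rational Mech. Anal. \textbf{18} (1965).

\bibitem[vdVW96]{vdVW} A.~W. van der Vaart and J.~A. Wellner, \emph{Weak convergence and empirical processes}, Springer, 1996.

\end{thebibliography}

\end{document}
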